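\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\ee}{\mathbf e}
\newcommand{\del}{\partial}
\newcommand{\zbar}{\overline z}
\newcommand{\ga}{\mathfrak a}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}

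\title{Levi-Flat Three-Tori in Elliptic Painlev\'e Surfaces\\ and K3 Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The monopoles of rank one on a 3-dimensional torus form a holomorphic symplectic surface, which the Higgs field fibres by Levi-flat 3-tori. We prove that this fibration survives every small holomorphic symplectic deformation, without any Diophantine condition. We deduce that an elliptic Painlev\'e surface whose shift generates a dense subgroup, and a very general polarized K3 surface of any degree, are fibred over an interval by such tori outside a closed set of measure zero. Almost all of these surfaces are, outside that set, quotients of a half-space or a slab in $\C^2$ by three translations. We also prove that every K3 surface contains an immersed real analytic Levi-flat 3-torus, which can be chosen embedded except possibly in one explicit family.
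\end{abstract}

\section{Introduction}

Mochizuki \cite{Mochizuki} identified monopoles with Dirac type singularity on a flat 3-torus with polystable parabolic difference modules of degree $0$ on an elliptic curve. This is the elliptic case of the non-abelian Hodge theory proposed by Kontsevich and Soibelman. The next question is what the moduli spaces are as complex manifolds. For flat bundles on a curve, the Riemann--Hilbert correspondence answers it with an affine variety. In the elliptic case no such model is available, and one meets small divisors already at infinity.

In this paper, we answer the question for the basic 2-dimensional examples, the elliptic Painlev\'e surfaces, when the shift generates a dense subgroup. The method also applies to K3 surfaces. It gives an analogue of elliptic fibrations for certain irrational classes, and a uniformization of almost every projective K3 surface outside a set of measure zero. Monopoles supply the model and the guiding idea, but the proofs do not use gauge theory.

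\subsection{Monopoles of rank one and bands}

Let $\mathcal M=(\R_t\times\C_w)/\Gamma$ be a 3-torus with the mini-complex structure of \cite{Mochizuki}. A monopole of rank one without singularity is gauge equivalent to
\[
\nabla=d+\ii\bigl(\theta\,dt+\Re(z\,d\overline w)\bigr),\qquad \phi=-\ii h,
\]
where $(\theta,z,h)\in\R\times\C\times\R$ is constant. Put $y:=\theta+\ii h$, and let $\Lambda\subset\R_\theta\times\C_z$ be $2\pi$ times the dual lattice of $\Gamma$. The moduli space is the holomorphic symplectic surface
\[
A_\Lambda:=\C^2_{y,z}/\Lambda=\T\times\R_h,\qquad \T:=(\R\times\C)/\Lambda,\qquad \Omega_0:=dy\wedge dz .
\]
We call it a \emph{flat model}. The function $h$ is pluriharmonic, and its levels are Levi-flat tori.

\begin{Definition}
A \emph{band} in a holomorphic symplectic surface $(S,\Omega)$ is an open subset $U$ with a proper pluriharmonic submersion $H\colon U\to J$ onto an open interval, whose levels are 3-tori. The levels are real analytic, and they are foliated by complex curves, called the \emph{leaves}. The band is \emph{irrational} if each leaf is dense in its level. It is \emph{flat} if $(U,\Omega)$ is isomorphic to $(\T\times J',\Omega_0)$ for a flat model and an interval $J'$. Its \emph{period group} is $\Pi(U):=\{\int_\gamma\Omega\mid\gamma\in H_2(U,\Z)\}\subset\C$.
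\end{Definition}

The period group of $A_\Lambda$ is homothetic to the image of $\Gamma$ in $\C_w$. In the notation of \cite{Mochizuki}, this image is $\Gamma_0+\Z\ga$, where $\C/\Gamma_0$ is the elliptic curve and $\ga$ is the shift of the difference modules.

\begin{Theorem}[Section \ref{sec:persistence}]\label{thm:persistence}
For any $\Lambda$ and any $\delta>0$, there is $\epsilon>0$ with the following property. Let $a\in\R$ and $a+2\delta<b\le\infty$. Let $\Omega$ be a $C^\infty$-form on $\T\times(a,b)$ which is holomorphic symplectic for some complex structure, and which satisfies $\|\Omega-\Omega_0\|_{C^6}<\epsilon$. Then there is a band $U$ for $\Omega$ which contains $\T\times(a+\delta,b-\delta)$, and whose inclusion in $\T\times(a,b)$ is a homotopy equivalence.
\end{Theorem}

No arithmetic condition is imposed on $\Lambda$ or on $\Omega$. In contrast, Moser's theorem \cite{Moser} on the persistence of foliations of almost complex tori assumes a Diophantine direction. We shall need arithmetic only to conclude that a band is flat, and only in the weak form
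\begin{equation}\label{eq:D}
\lim_{n\to\infty}n^{-1}\log\dist(n\ga,\Gamma_0)=0 .
\end{equation}
This holds for almost every $\ga$.

\subsection{Elliptic Painlev\'e surfaces}

A \emph{Painlev\'e pair} $(X,C)$ is a smooth projective rational surface $X$ with a smooth anticanonical curve $C$ such that $C^2=0$. Equivalently, $X$ is the blow-up of $\PP^2$ at nine points of a smooth cubic, possibly infinitely near. We write $C=\C/\Gamma_0$, and we say that the pair has \emph{type} $(\Gamma_0,\ga)$ if the normal bundle $N$ of $C$ is $\mathcal O_C([\ga]-[0])$. The surfaces $X\setminus C$ are the phase spaces of the elliptic Painlev\'e equation \cite{Sakai}. They also arise as moduli spaces of elliptic difference equations of rank two with a reflection symmetry \cite{Rains}, where $\ga$ plays the role of the shift.

\subsubsection{Neighbourhoods of the elliptic curve}

\begin{Theorem}[Section \ref{sec:nbd}]\label{thm:nbd}
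Let $C$ be a smooth elliptic curve in a complex surface $S$, whose normal bundle $N$ has degree $0$. Let $\Omega$ be a holomorphic symplectic form on $S\setminus C$ with a simple pole along $C$. Then there is a band $(U,H)$ such that $U\cup C$ is a neighbourhood of $C$, and $H+(2\pi)^{-1}\log|w|$ is pluriharmonic across $C$ for any local equation $w$ of $C$. It is irrational if and only if $N$ is not torsion.
\end{Theorem}

We call such a band a \emph{band around $C$}.

\begin{Corollary}[Sections \ref{sec:nbd} and \ref{sec:change}]\label{cor:pair}
Let $(X,C)$ be a Painlev\'e pair of type $(\Gamma_0,\ga)$.
\begin{itemize}\itemsep=0pt
\item[(i)] $K_X^{-1}$ has a $C^\infty$ Hermitian metric with semipositive curvature, and $X\setminus C$ is not Stein. If $N$ is not torsion, all holomorphic functions on $X\setminus C$ are constant.
\item[(ii)] Suppose that $N$ is not torsion. Then $X\setminus C$ is biholomorphic to $X'\setminus C'$ for some Painlev\'e pair of type $(\Gamma'_0,\ga')$ if and only if $\Gamma'_0+\Z\ga'$ is homothetic to $\Gamma_0+\Z\ga$.
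\end{itemize}
\end{Corollary}

By (i), there is no affine character variety for any shift. By (ii), the surface remembers the mini-complex 3-torus rather than the elliptic curve, as suggested by \cite{Mochizuki} and by the monodromy constructions in \cite{Krichever,Rains}.

For Diophantine $N$, Theorem \ref{thm:nbd} follows from the theorems of Arnold \cite{Arnold} and Ueda \cite{Ueda}, and Brunella \cite{Brunella} deduced (i), partly answering a question from \cite{DPS}. Without the form $\Omega$, the conclusion can fail for other non-torsion $N$ \cite{Ueda}.

\begin{Remark}
We recall an announcement by Y.~Chen, Filip, Sun, Tosatti and J.~Zhang of a classification of K\"ahler surfaces with semipositive anticanonical bundle, which we have not been able to verify or to consult. It would contain Corollary \ref{cor:pair}(i), and perhaps a form of Theorem \ref{thm:nbd}. We claim no priority for these two statements. Our main results are the global Theorems \ref{thm:painleve}, \ref{thm:K3} and \ref{thm:every}.
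\end{Remark}

\subsubsection{Global structure}

\begin{Theorem}[Section \ref{sec:global}]\label{thm:painleve}
Let $(X,C)$ be a Painlev\'e pair of type $(\Gamma_0,\ga)$ such that $\Gamma_0+\Z\ga$ is dense in $\C$. There is a continuous surjection $H\colon X\to[0,\infty]$ with the following properties.
\begin{itemize}\itemsep=0pt
\item $H^{-1}(\infty)=C$, the compact set $H^{-1}(0)$ has Lebesgue measure zero, and $\{0<H<\infty\}$ is an irrational band around $C$.
\item The closed positive currents in $c_1(X)$ correspond bijectively to the probability measures on $[0,\infty]$.
\item If \eqref{eq:D} holds, $\{H>0\}$ is biholomorphic to the unit disc bundle in the unitary flat line bundle $N$.
\end{itemize}
\end{Theorem}

Thus Arnold's small tubular neighbourhood extends to almost all of $X$.

The idea comes from difference modules. In \cite{Mochizuki}, the position of a Dirac singularity along a $t$-line is recorded by a parabolic weight. When the $t$-lines are dense, the singularities can be slid until they almost cancel. The moduli space should therefore be isomorphic to arbitrarily small deformations of a resolution of $A_\Lambda/\{\pm1\}$, the moduli space of $SU(2)$-monopoles without singularity. On the surfaces, the sliding is the Painlev\'e dynamics itself.

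\subsection{K3 surfaces}

Let $(X,\Omega)$ be a K3 surface. A non-zero rational nef class of square zero defines an elliptic fibration of $X$. The following is an analogue for irrational classes.

\begin{Theorem}[Section \ref{sec:K3global}]\label{thm:K3}
Let $I\subset H^2(X,\Z)$ be a primitive isotropic sublattice of rank three with $I^\perp/I\simeq E_8(-1)^{\oplus2}$. Suppose that $\Pi:=\{\Omega\cdot e\mid e\in I\}$ is dense in $\C$. Then $I_\R\cap H^{1,1}(X)$ is a line, and some element of the Weyl group moves it to the line spanned by a nef class $\alpha$. There is a continuous surjection $H\colon X\to[0,1]$ with the following properties.
\begin{itemize}\itemsep=0pt
\item $H^{-1}(0)$ and $H^{-1}(1)$ have Lebesgue measure zero, and $U:=\{0<H<1\}$ is an irrational band with period group $\Pi$.
\item $\alpha$ contains a $C^\infty$ semipositive form which vanishes on the leaves. The closed positive currents in $\alpha$ correspond bijectively to the probability measures on $[0,1]$.
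\item If $\Pi=\Gamma_0\oplus\Z\ga$ for a lattice $\Gamma_0$ and \eqref{eq:D} holds, $U$ is flat.
\end{itemize}
\end{Theorem}

\begin{Corollary}\label{cor:K3}
Consider the period domain of all K3 surfaces, or that of the polarized K3 surfaces of a fixed degree. Outside countably many proper real analytic subsets, every lattice $I$ as above has dense periods. For almost every period, $X$ has an open subset of full measure which is biholomorphic to the quotient of $\{0<\Im y<1\}\subset\C^2$ by a group of translations of rank three.
\end{Corollary}

This applies, for example, to almost every quartic surface in $\PP^3$. For an arbitrary K3 surface, let $P\subset H^2(X,\R)$ be the plane spanned by $\Re\Omega$ and $\Im\Omega$.

\begin{Theorem}[Section \ref{sec:every}]\label{thm:every}
Every K3 surface $X$ admits a local biholomorphism $U\to X$ from a band. It can be chosen injective unless $P\cap H^2(X,\Z)$ is generated by one vector of square $2$.
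\end{Theorem}

We do not know whether the exception is necessary.

Koike and Uehara \cite{KU1,KU2} constructed K3 surfaces containing flat bands, including projective ones, by gluing Painlev\'e pairs along Arnold's neighbourhoods. Lequen \cite{Lequen} deduced that almost every K3 surface contains such a band. These works rely on Diophantine conditions. To our knowledge, it was not known that a band can be extended to a set of full measure, apart from special cases such as Kummer surfaces. The idea of transporting an open property along orbits in the period domain is due to Verbitsky \cite{Verbitsky}, and it was applied to Levi-flat tori in \cite{Lequen}. Theorem \ref{thm:K3} should also be compared with \cite{SSV}, where a sufficiently general nef class of square zero is shown to contain only one closed positive current.

\section{Preliminary}

We put $\ee(x):=\exp(2\pi\ii x)$ and $d^c:=\ii(\overline\del-\del)$. Volumes are computed with $\Omega\wedge\overline\Omega$. Note that a real surface in $(S,\Omega)$ is a complex curve if and only if $\Omega$ vanishes on it.

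\subsection{Flat models}\label{sec:flat}

Let $\omega$ be a constant complex 2-form on $\R^3$ whose real and imaginary parts are linearly independent. Two such real forms have a common linear factor. Hence $\omega=d\theta\wedge dz$ for some linear coordinate system $(\theta,z)\in\R\times\C$, which can locally be chosen continuously in $\omega$.

Let $C=\C/(\Z\alpha_1+\Z\alpha_2)$. A line bundle $N$ of degree $0$ on $C$ is the quotient of $\C_W\times\C_z$ by $(W,z)\mapsto(\ee(\beta_j)W,z+\alpha_j)$ $(j=1,2)$, where $\beta_j\in\R$. By setting $W=\ee(y)$, we identify the complement of the zero section with $A_\Lambda$, where $\Lambda$ is generated by $(1,0)$, $(\beta_1,\alpha_1)$ and $(\beta_2,\alpha_2)$. The periods of $\Omega_0$ are generated by $\alpha_1$, $\alpha_2$ and $\beta_1\alpha_2-\beta_2\alpha_1$. By Abel's theorem, the last number represents $N^{\pm1}$ in $\Pic^0(C)\simeq C$.

\subsection{Normal form of a band}\label{sec:normal}

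Let $(U,H)$ be a band. The form $\eta:=2\ii\del H$ is closed and holomorphic, and $\Im\eta=dH$. Its periods define $\beta\colon\pi_1(U)\simeq\Z^3\to\R$. We have $\beta\neq0$, because $\eta$ restricts to a real form without zeros on a compact level. Define $\xi$ by $\iota_\xi\Omega=-\eta$. Since $\eta(\xi)=0$, the complex flow of $\xi$ preserves the levels, and so it is complete.

On the universal covering $\widetilde U$, take $y$ with $dy=\eta$ and $\Im y=H$. Choose real vector fields $v_1,v_2$ on $U$ with $\eta(v_1)=1$ and $\eta(v_2)=\ii$. Since $H$ is proper, their flows trivialize $y\colon\widetilde U\to\R+\ii J$. The fibres are thus connected and simply connected, and $y$ is a holomorphic principal $\C$-bundle. The band is irrational if and only if the image of $\beta$ is dense. Otherwise all leaves are compact.

Since $\eta\wedge\Omega=0$, we have
\begin{equation}\label{eq:beta}
\beta\wedge[\Omega]=0\quad\text{in }H^3(U,\C).
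\end{equation}
Suppose that $\Pi(U)$ spans $\C$ over $\R$. By \eqref{eq:beta}, the kernel of $[\Omega]\colon H_2(U,\R)\to\C$ is the line dual to $\beta$. Hence $U$ is irrational if and only if $\Pi(U)$ has rank three.

Choose a base $\lambda_0,\lambda_1,\lambda_2$ of $\pi_1(U)$ with $\beta(\lambda_0)\ne0$, and rescale $H$ so that $\beta(\lambda_0)=1$. Then $\widetilde U/\Z\lambda_0$ is a principal $\C$-bundle over an annulus with coordinate $W=\ee(y)$, and therefore it is trivial. We obtain a coordinate $z$ such that $\Omega=dy\wedge dz$, and $\mu\in\pi_1(U)$ acts by
\begin{equation}\label{eq:normal}
(y,z)\longmapsto\bigl(y+\beta(\mu),\,z+c_\mu(y)\bigr),\qquad c_\mu(y)=\sum_{n\in\Z}c_{\mu,n}\ee(ny),\qquad c_{\lambda_0}=0 .
\end{equation}
Suppose that $U$ is irrational. For $n\neq0$, one of the numbers $\ee(n\beta(\lambda_j))-1$ $(j=1,2)$ is non-zero. Since the maps \eqref{eq:normal} commute, there is a unique $g_n\in\C$ such that
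\begin{equation}\label{eq:gn}
c_{\mu,n}=\bigl(\ee(n\beta(\mu))-1\bigr)g_n\quad\text{for all }\mu .
\end{equation}

\begin{Lemma}\label{lem:flat}
If $\Pi(U)=\Gamma_0\oplus\Z\ga$ for a lattice $\Gamma_0$ and \eqref{eq:D} holds, then $U$ is flat.
\end{Lemma}

\begin{proof}
Choose the base so that the periods $\alpha_j$ on $\lambda_0\wedge\lambda_j$ $(j=1,2)$ generate $\Gamma_0$. By \eqref{eq:beta}, we have $\beta(\lambda_0)\ne0$, and after the normalization above $\pm\ga\equiv\beta(\lambda_1)\alpha_2-\beta(\lambda_2)\alpha_1$ modulo $\Gamma_0$. Thus \eqref{eq:D} says that $\max_j|\ee(n\beta(\lambda_j))-1|=e^{-o(|n|)}$. By \eqref{eq:gn}, the series $g(y)=\sum_{n\neq0}g_n\ee(ny)$ converges on the whole strip. In the coordinates $(y,z-g(y))$, the deck transformations are translations.
\end{proof}

\begin{Lemma}\label{lem:volume}
If $U$ is irrational, $H_*(\Omega\wedge\overline\Omega)$ is a constant multiple of the Lebesgue measure on $J$.
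\end{Lemma}

\begin{proof}
Fix $h\in J$. The density at $h$ is proportional to the volume of the level $(S^1\times\C)/\Z^2$ for the product measure on $S^1\times\C$. By subtracting a partial sum of $\sum g_n\ee(ny)$ from $z$, we can make $c_{\lambda_j}-c_{\lambda_j,0}$ arbitrarily small on $\{\Im y=h\}$. Hence $c_\mu=c_{\mu,0}+o(|\mu|)$ for $\mu\in\Z^2$, uniformly on this line.

The points $(y,0)$ and $\mu(y,0)$ are joined by a path in $S^1\times\{0\}$ followed by a flow line of $\xi$. Its length for an invariant metric is $O(1+|c_\mu(y)|)$. Thus $|\mu|=O(1+|c_\mu(y)|)$, and $\mu\mapsto c_{\mu,0}$ embeds $\Z^2$ as a lattice. Let $V$ be its covolume, which is independent of $h$. The set $S^1\times\{|z|<R\}$ has volume $\pi R^2$, and it contains $\pi R^2/V+o(R^2)$ points of each orbit, uniformly. Hence the level has volume $V$.
\end{proof}

\subsection{Bands in compact surfaces}

In this subsection, either $S=X$ is a K3 surface, or $S=X\setminus C$ for a Painlev\'e pair. In the second case we consider only bands around $C$. For such a band, the sets $\{H\ge a\}\cup C$ are compact, because the levels are connected and $H$ tends to $\infty$ along $C$.

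For $a\in J$, let $T_a$ be the closed positive current $dd^c\max(H,a)$ on $U$, extended by zero to $X$. For $f\in C_c^\infty(J)$, we have
\[
\omega_f:=f(H)\,dH\wedge d^cH=\int_Jf(a)T_a\,da .
\]
This is a closed $C^\infty$-form on $X$. It is semipositive if $f\ge0$, it is exact if $\int f=0$, and $\omega_f^2=0$. Hence the $T_a$ have a common class, which is non-zero, nef and of square zero. We call it the \emph{class of the band}. For a band around $C$, it is $[C]$ by the Poincar\'e--Lelong formula.

\begin{Lemma}\label{lem:union}
Let $(U_j,H_j)$ be irrational bands whose classes are proportional, and any two of which meet. Then $\bigcup U_j$ is an irrational band, whose levels are those of the $U_j$.
\end{Lemma}

\begin{proof}
The product of semipositive forms $\omega_f$ attached to $U_1$ and to $U_2$ has integral zero, and so it vanishes. Hence the two foliations coincide on $U_1\cap U_2$. Let $M_1$ and $M_2$ be the levels through a point of $U_1\cap U_2$, and let $L$ be the leaf of $U_1$ through it. Then $L\cap M_2$ is open and closed in $L$. Thus $M_1=\overline L\subset M_2$, and by symmetry $M_1=M_2$. Locally we have $H_2=g(H_1)$, and $dd^cH_2=0$ implies $g''=0$.

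The levels of all the $U_j$ therefore form a partition of $\bigcup U_j$ into compact sets, each of which has a fundamental system of saturated neighbourhoods. The quotient is a connected Hausdorff 1-manifold with an affine structure, and the quotient map is a fibre bundle. The quotient is not a circle, since otherwise $\bigcup U_j=X$, whereas $X$ is simply connected. An affine coordinate on it gives the required function.
\end{proof}

\begin{Proposition}\label{prop:filling}
Let $(U,H)$ be an irrational band of class $\alpha$, such that $X\setminus U$ has measure zero. After adding a constant, $H$ extends to a continuous surjection $X\to[0,\ell]$ with $U=\{0<H<\ell\}$. For a K3 surface, $\ell<\infty$. For a Painlev\'e pair, $\ell=\infty$ and $H^{-1}(\infty)=C$. The currents $T_a$ have limits $T_0$ and $T_\ell$, and $m\mapsto\int T_a\,dm(a)$ is a bijection from the probability measures on $[0,\ell]$ to the closed positive currents in $\alpha$.
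\end{Proposition}

\begin{proof}
By Lemma \ref{lem:volume}, $J$ is bounded in the first case and bounded below in the second. So we may assume $J=(0,\ell)$. Each level divides the simply connected manifold $X$ into two components. A point of $X\setminus U$ is on the same side of all levels, and we set $H=0$ or $H=\ell$ there accordingly. This extension is continuous. By letting $a$ tend to $0$ in $\max(H,a)$, and to $\ell$ in $\min(H,a)$, we see that $T_0$ and $T_\ell$ exist and that $dd^cH=T_0-T_\ell$. Each $T_a$ is supported on $H^{-1}(a)$, and its mass for a K\"ahler form is independent of $a$. This gives the injectivity.

Let $T\in\alpha$ be closed and positive. Since $\alpha^2=0$, we have $T\wedge\omega_f=0$ for all $f\ge0$. By positivity, the pull back of $T$ to $\widetilde U$ is $\ii\,dy\wedge d\overline y$ times a measure. By closedness, this measure comes from the strip. It is invariant under the image of $\beta$, and hence under all real translations. Therefore $T=\int_JT_a\,dm(a)+T'$, where $m$ is a measure of mass $1-c\le1$, and $T'\in c\alpha$ is closed, positive and supported on $X\setminus U$.

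Write $T'-cT_0=dd^cu$ with $u\in L^1(X)$. Then $u$ is pluriharmonic on $U$. It is bounded on each leaf, which is covered by $\C$. So it is constant on each level, and it is an affine function of $H$ on $U$. Since $U$ has full measure, $dd^cu$ is a multiple of $T_0-T_\ell$. Thus $T'$ is a linear combination of $T_0$ and $T_\ell$. The coefficients are non-negative because the supports are disjoint.
\end{proof}

\section{Persistence of bands}\label{sec:persistence}

We prove Theorem \ref{thm:persistence}. The implied constants depend only on $\Lambda$ and $\delta$.

The average of $\Omega_{|\T\times\{h\}}$ is a constant form which is independent of $h$. By Section \ref{sec:flat}, after a linear change of $(\theta,z)$ which is $O(\epsilon)$-close to the identity, we may assume that it is $d\theta\wedge dz$. We redefine $y$ and $\Omega_0$ accordingly. Then $\rho:=\Omega-\Omega_0$ is exact, and $\|\rho\|_{C^6}=O(\epsilon)$. Put $J_0:=(a+\delta/2,b-\delta/2)$. For each $c\in J_0$, we can write
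\[
\rho=d\gamma,\qquad\|\gamma\|_{C^6}=O(\epsilon)\qquad\text{on }\{|h-c|<\delta/2\}.
\]
Indeed, we use the Green operator on $\T\times\{c\}$, and then integrate in $h$. Let $\mathcal F$ denote the foliation of $\T$, or of $\T\times J_0$, tangent to $\C_z$.

\subsection{A linear estimate}

Let $\|\cdot\|_4$ be the norm of the Sobolev algebra $L^2_4(\T)\subset C^2(\T)$, defined by Fourier series. For a character $e_\nu$ of $\T$, we have
\[
\del_{\zbar}e_\nu=m_\nu e_\nu,\qquad \del_ze_\nu=-\overline{m}_\nu e_\nu
\]
for some $m_\nu\in\C$. These numbers are the small divisors. Let $\mathcal B$ be the Banach space of functions $\varphi\colon\T\to\C$ such that $\|\varphi\|_{\mathcal B}:=\|\varphi\|_4+\|\del_{\zbar}\varphi\|_4$ is finite. Note that $\|\del_z\varphi\|_4=\|\del_{\zbar}\varphi\|_4$. Let $G$ be the operator on formal Fourier series which multiplies $e_\nu$ by $m_\nu^{-1}$ if $m_\nu\ne0$, and by $0$ otherwise.

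\begin{Lemma}\label{lem:linear}
Suppose that $A$, $B$ and $R:=\del_{\zbar}A-\del_zB$ belong to $L^2_4(\T)$. Then $GR\in\mathcal B$, $\del_{\zbar}GR=R$, and
\[
\|GR\|_{\mathcal B}\le\|A\|_4+\|B\|_4+\|R\|_4 .
\]
\end{Lemma}

\begin{proof}
The Fourier coefficients satisfy $R_\nu=m_\nu A_\nu+\overline m_\nu B_\nu$. If $m_\nu=0$, then $R_\nu=0$. Otherwise $(GR)_\nu=A_\nu+(\overline m_\nu/m_\nu)B_\nu$, and $|\overline m_\nu/m_\nu|=1$.
\end{proof}

This is the familiar unitarity of the Beurling transform. The point is that the whole non-linear term has the required form, because $\Omega$ is closed. For compact leaves, the same observation underlies the unobstructedness theorem of McLean \cite{McLean}.

\subsection{Construction of the leaves}

Following Moser \cite{Moser}, we look for all the leaves of a torus at once. Fix $r>0$ such that $\|\varphi\|_{\mathcal B}\le r$ implies $\sup|\varphi|<\delta/4$. For such $\varphi$ and for $c\in J_0$, define
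\[
F_{c,\varphi}\colon\T\longrightarrow\T\times(a,b),\qquad(\theta,z)\longmapsto(y,z)=\bigl(\theta+\ii c+\varphi(\theta,z),\,z\bigr).
\]
On the leaves of $\mathcal F$, we have $F_{c,\varphi}^*\Omega_0=\del_{\zbar}\varphi\,d\zbar\wedge dz$. On the leaves, we also write
\[
F_{c,\varphi}^*\gamma=A\,dz+B\,d\zbar,\qquad F_{c,\varphi}^*\rho=R\,d\zbar\wedge dz .
\]
Then $R=\del_{\zbar}A-\del_zB$, and $R=R(c,\varphi)$ is independent of the choice of $\gamma$.

Each of $A$, $B$ and $R$ is a finite sum of terms $(g\circ F_{c,\varphi})\cdot Q$. Here $g$ is a coefficient of $\gamma$ or $\rho$, and $Q$ is a polynomial of degree at most two in $\del_z\varphi$, $\del_{\zbar}\varphi$ and their conjugates. No derivative of $\varphi$ transversal to $\mathcal F$ occurs. By the standard properties of composition with a smooth function in a Sobolev algebra, $A$, $B$ and $R$ are $C^\infty$-maps of $(c,\varphi)$ with values in $L^2_4(\T)$. They and their first derivatives are $O(\epsilon)$. (We keep $\gamma$ fixed when we differentiate in $c$.)

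By Lemma \ref{lem:linear}, $\Psi(c,\varphi):=-GR(c,\varphi)$ is a $C^\infty$-map with values in $\mathcal B$, and $\Psi$ and its first derivative are $O(\epsilon)$. If $\epsilon$ is small, $\Psi(c,\cdot)$ is a contraction of the ball of radius $r$. Its fixed point $\varphi_c$ depends smoothly on $c$, and
\[
\del_{\zbar}\varphi_c+R(c,\varphi_c)=0,\qquad\|\varphi_c\|_{\mathcal B}+\|\del_c\varphi_c\|_{\mathcal B}=O(\epsilon).
\]
Define $F\colon\T\times J_0\to\T\times(a,b)$ by $F(x,c):=F_{c,\varphi_c}(x)$. It is of class $C^2$, and it is $O(\epsilon)$-close to the inclusion in $C^1$. Hence it is a diffeomorphism onto an open subset $U\supset\T\times(a+\delta,b-\delta)$. The form $\widetilde\Omega:=F^*\Omega$ vanishes on $\mathcal F$, so the leaves of $\mathcal F$ are complex curves for the complex structure induced by $F$.

\subsection{The transversal complex structure}

Let $\sigma_1$ and $\sigma_2$ be the restrictions of $\iota_{\del_\theta}\widetilde\Omega$ and $\iota_{\del_c}\widetilde\Omega$ to the leaves. They are of type $(1,0)$. They are closed by the Cartan formula, because the flows of $\del_\theta$ and $\del_c$ preserve $\mathcal F$. So they are holomorphic on each leaf. We have $\sigma_1=dz+O(\epsilon)$ and $\sigma_2=\ii\,dz+O(\epsilon)$. A primitive of $\sigma_1$ therefore maps the universal covering of a leaf biholomorphically onto $\C$. By the Liouville theorem, the function $\kappa:=\sigma_2/\sigma_1=\ii+O(\epsilon)$ is constant on each leaf.

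The form $\widetilde\Omega$ identifies the normal bundle of a leaf with its cotangent bundle, complex linearly. Hence $\del_c=\kappa\,\del_\theta$ in the normal bundle. In other words, $d\theta+\kappa\,dc$ is of type $(1,0)$.

Suppose that the leaves of $\mathcal F$ are dense in $\T$. Then $\kappa$ depends only on $c$. Thus $d\theta+\kappa\,dc$ is closed, and hence holomorphic. The function $H:=\int\Im\kappa(c)\,dc$ makes $U$ a band.

Otherwise all leaves are compact, and the leaf space is $S^1\times J_0$. The form $d\theta+\kappa\,dc$ defines a conformal structure on it, for which the projection from $U$ is holomorphic. Let $W$ be a uniformization onto a round annulus $\{r_1<|W|<r_2\}$, where $0\le r_1<r_2\le\infty$. The function $H:=\log|W|$ makes $U$ a band. This completes the proof of Theorem \ref{thm:persistence}.\qed

\section{Elliptic Painlev\'e surfaces}

\subsection{Bands around an elliptic curve}\label{sec:nbd}

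\begin{proof}[Proof of Theorem \ref{thm:nbd}]
Choose a $C^\infty$ tubular neighbourhood of $C$ which induces the identity on $N$. We use the coordinates $(W,z)$ of Section \ref{sec:flat}, and rescale $\Omega$ so that it has the same residue as $\Omega_0$. Locally, $S$ has holomorphic coordinates $(w',z')$ which are $C^\infty$-functions of $(W,z)$ satisfying $w'=W+O(|W|^2)$ and $z'=z+O(|W|)$. A $C^\infty$-function which is $O(|W|^j)$ is $O(e^{-2\pi jh})$ together with all its derivatives in $(\theta,h,z)$. It follows that
\begin{equation}\label{eq:decay}
\Omega-\Omega_0=O(e^{-2\pi h})\quad\text{with all derivatives}.
\end{equation}
Theorem \ref{thm:persistence} gives a band $(U,H)$ such that $U\cup C$ is a neighbourhood of $C$. By \eqref{eq:decay}, it has the same periods as the flat model. So it is irrational exactly when $N$ is not torsion.

Since $H$ is proper and punctured tubular neighbourhoods are connected, $H$ tends to an end point of $J$ along $C$. We may assume that it is $\sup J$. Then $-H$ extends to a plurisubharmonic function on $U\cup C$, and $-dd^cH=k[C]$ with $k\ge0$ by the support theorem. If $k=0$, then $H$ is pluriharmonic on $U\cup C$ and attains its maximum on $C$, which is impossible. We divide $H$ by $k$.
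\end{proof}

For a band around $C$, both $\eta$ and $\Omega$ have logarithmic poles along $C$. Hence $\xi$ extends to a vector field without zeros, tangent to $C$. Let $\lambda_0$ be a small loop around $C$. Then $W=\ee(y)$ makes the universal covering of $U\cup C$ a principal $\C$-bundle over a disc. Therefore:
\begin{equation}\label{eq:disc}
\text{in \eqref{eq:normal}, we may assume that $z$ extends across $C$, and that $c_{\mu,n}=0$ for $n<0$.}
\end{equation}
If \eqref{eq:D} holds, the function $g$ in the proof of Lemma \ref{lem:flat} is holomorphic at $W=0$. In that case $U\cup C$ is biholomorphic to a disc bundle in $N$.

\begin{proof}[Proof of Corollary \ref{cor:pair}(i)]
Let $\chi$ be a convex $C^\infty$-function on $J$ which is constant near $\inf J$, and such that $\chi(x)=x$ for large $x$. Extend $\chi(H)$ to $X\setminus C$ by that constant. Let $s$ be a section of $K_X^{-1}$ with divisor $C$. The formula $|s|=\exp(-2\pi\chi(H))$ defines a $C^\infty$-metric with semipositive curvature.

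A holomorphic function on $X\setminus C$ is bounded on each leaf, and hence constant on it. So $X\setminus C$ is not Stein. If $N$ is not torsion, the function is constant on a real hypersurface, and hence constant.
\end{proof}

\subsection{Change of the elliptic curve}\label{sec:change}

\begin{proof}[Proof of Corollary \ref{cor:pair}(ii)]
By (i), the complex manifold $X\setminus C$ determines $\Omega$ up to a scalar. The group $\Pi:=\Gamma_0+\Z\ga$ consists of the periods over the classes which can be represented outside any compact subset. This proves the necessity.

Conversely, let $\Pi=\Gamma_0'\oplus\Z\ga'$. Take a band around $C$ with coordinates as in \eqref{eq:disc}. We identify $\pi_1(U)$ with $\Lambda$ by $\mu\mapsto(\beta(\mu),c_{\mu,0})$. There is a primitive $\lambda\in\Lambda$ such that $\Gamma'_0=\Omega_0(\lambda,\Lambda)$. Since $\Gamma_0'$ is a lattice, $b:=\beta(\lambda)$ is non-zero. We may assume $b>0$.

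For $n\ge1$, let $k_n$ be a positive integer nearest to $nb$. Put
\[
u_n(y):=\frac{\ee(ny)-\ee(k_ny/b)}{\ee(nb)-1}\quad(nb\ne k_n),\qquad u_n(y):=\frac yb\,\ee(ny)\quad(nb=k_n).
\]
Then $u_n(y+b)-u_n(y)=\ee(ny)$. For large $n$, we have $|\ee(nb)-1|\ge4|nb-k_n|$, and hence $|u_n(y)|\le2b^{-1}|y|e^{-\pi n\Im y}$ for $\Im y>0$. Thus
\[
g(y):=c_{\lambda,0}\,y/b+\sum_{n\ge1}c_{\lambda,n}u_n(y)
\]
converges for large $\Im y$, and $g(y+b)-g(y)=c_\lambda(y)$. The sum over $n$ tends to $0$ as $\Im y\to\infty$ in any vertical strip.

In the coordinates $y$ and $z':=z-g(y)$, the functions $c_\mu$ are replaced by functions $c'_\mu$ with $c'_\lambda=0$. By commutativity, each $c'_\mu$ has period $b$. It tends to $\Omega_0(\lambda,\mu)/b$ as $\Im y\to\infty$, and so it is holomorphic in $W':=\ee(y/b)$ at $W'=0$. These limits form the lattice $b^{-1}\Gamma'_0$. Hence $\Lambda/\Z\lambda$ acts freely and properly on $\{|W'|<r\}\times\C$ for small $r$. The quotient compactifies $X\setminus C$ to a surface $X'$ by adding a curve $C'\simeq\C/\Gamma'_0$, and $\Omega=dy\wedge dz'$ has a simple pole along $C'$.

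All plurigenera of $X'$ vanish, and $b_1(X')\le b_1(X\setminus C)=0$. So $X'$ is rational. The normal bundle of $C'$ is flat, and the periods at infinity are still $\Pi$. By Section \ref{sec:flat}, the type of $(X',C')$ is $(\Gamma_0',\pm\ga')$. The two signs differ by an automorphism of $C'$.
\end{proof}

\subsection{Global structure}\label{sec:global}

Fix $(C,N)$, and let $A_\Lambda$ be the corresponding flat model. All symplectic forms are normalized to have the same residue as $\Omega_0$.

\subsubsection{A special pair}

The involution $(W,z)\mapsto(W^{-1},-z)$ of $\PP(N\oplus\mathcal O_C)\supset A_\Lambda$ preserves $\Omega_0$ and exchanges the two boundary curves. It has eight fixed points, all in $\{h=0\}$. Let $X_0$ be the minimal resolution of the quotient. The boundary curves give one anticanonical curve $C$ with normal bundle $N$. There are no non-zero holomorphic 1-forms on $X_0$, so $(X_0,C)$ is a Painlev\'e pair by Castelnuovo's criterion. (The surface $X_0\setminus C$ is the familiar Kummer model of the ALH spaces; see \cite{ChenChen}.) The flat band $\{h>0\}$ embeds in $X_0$ with complement of measure zero.

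\subsubsection{The Painlev\'e dynamics}

Let $e_0,\ldots,e_9$ be the standard base of $\Z^{1,9}$, and put $f:=3e_0-e_1-\cdots-e_9$. Let $\chi\colon\Z^{1,9}\to\Pic(C)$ be a homomorphism with $\deg\chi(v)=v\cdot f$ and $\chi(f)=N$. Embed $C$ in $\PP^2$ by $\chi(e_0)$, and blow up the points $\chi(e_1),\ldots,\chi(e_9)$ on its successive strict transforms. We obtain a smooth family of Painlev\'e pairs $(X_\chi,C)$, which contains every pair with normal bundle $N$. We have $f^\perp=\Z f\oplus E$ with $E\simeq E_8(-1)$. After a translation of $C$, we may fix the point $\chi(e_9)$. The parameter space is then $\Hom(E,\Pic^0(C))$.

We use the classical Cremona action; see \cite{McMullen,Sakai}. For any $w$ in the affine Weyl group of type $E_8$, the pairs $X_\chi$ and $X_{\chi\circ w}$ are isomorphic, by an isomorphism which is the identity on $C$. Indeed, consider the reflection in a simple root $v$. If $\chi(v)$ is trivial, it does not change $\chi$. Otherwise, it exchanges two distinct points, or it is the quadratic transformation at three non-collinear points.

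For each $v'\in E$, the affine Weyl group contains a translation which acts on $f^\perp$ by $v\mapsto v-(v\cdot v')f$. Since $E$ is unimodular, the translations move $\chi_{|E}$ by arbitrary elements of $\Hom(E,\Z N)$. We obtain the following.

\begin{Lemma}\label{lem:dense}
Suppose that $N$ generates a dense subgroup of $\Pic^0(C)$, and write $X_0=X_{\chi_0}$. For any Painlev\'e pair $(X,C)$ with normal bundle $N$, there are $\chi_j\to\chi_0$ and isomorphisms $X\simeq X_{\chi_j}$ which restrict to translations of $C$. In particular, they preserve the symplectic forms.\qed
\end{Lemma}

\begin{proof}[Proof of Theorem \ref{thm:painleve}]
Near $\chi_0$, choose a $C^\infty$-trivialization of the family which induces the identity on $C$ and on $N$. We obtain forms $\Omega_\chi$ on $X_0\setminus C$, which converge to $\Omega_0$ in $C^\infty$ on compact subsets as $\chi\to\chi_0$. The estimate \eqref{eq:decay} is uniform in $\chi$. Hence, for any $\delta>0$, we have $\Omega_\chi\to\Omega_0$ in $C^6$ on $\{h>\delta\}$.

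By Theorem \ref{thm:persistence} and the proof of Theorem \ref{thm:nbd}, if $\chi$ is close to $\chi_0$, then $X_\chi$ has an irrational band around $C$ which contains $\{h>2\delta\}$. The volume of the complement of $\{h>2\delta\}$ in $X_\chi\setminus C$ tends to that in $X_0\setminus C$, which is $O(\delta)$. By Lemma \ref{lem:dense}, $X\setminus C$ has irrational bands around $C$ whose complements have arbitrarily small volume. They all have the class $[C]$. By Lemma \ref{lem:union}, their union is an irrational band around $C$ of full measure. The theorem follows from Proposition \ref{prop:filling} and the observation after \eqref{eq:disc}.
\end{proof}

\section{K3 surfaces}

\subsection{Preliminary}

Let $\LL$ be the K3 lattice. We use the following standard facts; see \cite{Huybrechts}.
\begin{itemize}\itemsep=0pt
\item[(K1)] The periods of the small deformations of a marked K3 surface fill a neighbourhood of its period.
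\item[(K2)] Any Hodge isometry $H^2(X',\Z)\to H^2(X,\Z)$ is $\pm w\circ f^*$ for an isomorphism $f\colon X\to X'$ and an element $w$ of the Weyl group of $X$. Each Weyl orbit contains at most one nef class.
\item[(K3)] $O(\LL)$ acts transitively on the primitive vectors of a given square.
\end{itemize}
We also use a consequence of Ratner's theorem, due to Verbitsky \cite{Verbitsky} (see the erratum, and also \cite{BakkerLehn}).
\begin{itemize}
\item[(K4)] Let $P\subset\LL_\R$ be a positive plane such that $P\cap\LL$ has rank at most one. The closure of its $O(\LL)$-orbit contains every positive plane which contains $P\cap\LL$.
\end{itemize}

\subsection{Global structure}\label{sec:K3global}

Let $X$ and $I$ be as in Theorem \ref{thm:K3}. Since $I$ is primitive and isotropic, we can write $H^2(X,\Z)=(I\oplus I^*)\perp E$, where $I^*$ is isotropic and dual to $I$, and $E\simeq E_8(-1)^{\oplus2}$. Let $\omega\in I^*_\C$ be the component of $[\Omega]$, regarded as a linear form on $I$. Since $\omega(I)=\Pi$ is dense, $\Re\omega$ and $\Im\omega$ are linearly independent. So $I_\R\cap H^{1,1}(X)=I_\R\cap\ker\omega$ is a line. We put
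\[
\mathcal S:=\bigl\{\sigma\in I_\C+\omega+E_\C\bigm|\sigma^2=0,\ \sigma\cdot\overline\sigma=\Omega\cdot\overline\Omega\bigr\}.
\]
The projection $\mathcal S\to E_\C$ is a principal bundle for the 3-dimensional real vector space
\[
\mathcal K:=\bigl\{u\in I_\C\bigm|\omega\cdot u=0,\ \Re(\overline\omega\cdot u)=0\bigr\}.
\]

\begin{Lemma}\label{lem:kummer}
Some fibre of $\mathcal S\to E_\C$ consists of periods of marked Kummer surfaces, each of which contains a flat band of full measure whose second homology is identified with $I$.
\end{Lemma}

\begin{proof}
Identify $I$ with $H_2(\T,\Z)$ for a 3-torus $\T$. Choose a flat model $A_\Lambda$ whose periods are given by $\omega$. For $x\in\R\times\C$ and $l>0$, let $Y_x$ be the Kummer surface of
\[
\C^2\big/\bigl(\Lambda+\Z\,(x+(\ii l,0))\bigr).
\]
We choose $l$ so that $Y_x$ has the same volume as $X$. The band $\{0<h<l/2\}$ embeds in $Y_x$ with full measure.

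The second homology of a complex torus embeds primitively in that of its Kummer surface \cite{Huybrechts}. So the image $I_0$ of $H_2(\T,\Z)$ is primitive and isotropic. A level of the band divides $Y_x$ into two parts, each containing eight exceptional curves. By the Mayer--Vietoris sequence, $I_0^\perp$ is the sum of the images of their second homology groups, and these images are orthogonal. Hence the even unimodular definite lattice $I_0^\perp/I_0$ of rank $16$ is decomposable, and it is $E_8(-1)^{\oplus2}$. Therefore $I_0\simeq I$ extends to an isometry $H^2(Y_0,\Z)\simeq H^2(X,\Z)$.

Identify the complex tori with $\T\times(\R/\Z)_s$ by $(p,s)\mapsto p+s(x+(\ii l,0))$. This marks all the $Y_x$. Their periods lie in $\mathcal S$, and they differ from that of $Y_0$ by the class of $ds\wedge\iota_x\omega$, which belongs to $I_\C$. The linear map $x\mapsto\iota_x\omega$ is injective. By comparing dimensions, these periods fill a fibre.
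\end{proof}

\begin{Lemma}\label{lem:eichler}
There are isometries $\gamma_j$ of $H^2(X,\Z)$, which fix $I$ pointwise, such that $\gamma_j[\Omega]$ converges to a point of this fibre.
\end{Lemma}

\begin{proof}
For $e\in I$ and $v\in I^\perp$, consider the Eichler transvection
\[
x\longmapsto x+(x\cdot e)v-(x\cdot v)e-\tfrac12v^2(x\cdot e)e .
\]
It fixes $I$ pointwise and preserves $\mathcal S$. For $v\in E$, it acts on the base $E_\C$ as the translation by $\omega(e)v$. Since $\omega(I)$ is dense in $\C$, these translations generate a dense subgroup of $E_\C$.

For $v\in I$, it acts on $\mathcal S$ as the translation by $\omega(e)v-\omega(v)e\in\mathcal K$. The resulting linear map $\bigwedge^2I_\R\to\mathcal K$ is injective, because a non-zero bivector on $\R^3$ cannot be annihilated by both $\Re\omega$ and $\Im\omega$. Hence these translations form a lattice in $\mathcal K$.

We first move $[\Omega]$ so that its image in $E_\C$ converges to the given point. We then move it along the fibres into a fixed compact set, and take a subsequence.
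\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:K3}]
Let $Y$ be the marked Kummer surface whose period is the limit in Lemma \ref{lem:eichler}. By (K1), for large $j$, $\gamma_j[\Omega]$ is the period of a small deformation $(Y_j,\Omega_j)$ of $Y$. In a $C^\infty$-trivialization, $\Omega_j$ converges to the symplectic form of $Y$. Apply Theorem \ref{thm:persistence} to larger and larger relatively compact parts of the flat band of $Y$. We obtain bands $U_j\subset Y_j$ whose complements have volume tending to zero, and whose second homology is $I$. Their period group is $\Pi$, which has rank three because it is dense. So they are irrational.

The class of $U_j$ is represented by a $(1,1)$-form with compact support in $U_j$. Hence it spans the line $I_\R\cap\ker\omega$. By (K2), there are isomorphisms $f_j\colon X\to Y_j$ with $f_j^*=\pm w_j\gamma_j^{-1}$, where $w_j$ is in the Weyl group of $X$. In particular $f_j^*\Omega_j=\pm\Omega$. Since $\gamma_j$ fixes $I$, the class of $f_j^{-1}(U_j)$ is a nef generator of $w_j(I_\R\cap\ker\omega)$. The Weyl group preserves the positive cone, so by (K2) these classes are all proportional to one nef class $\alpha$.

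For large $j$, each $f_j^{-1}(U_j)$ has more than half of the volume, and so any two of them meet. By Lemma \ref{lem:union}, their union is an irrational band of full measure. The theorem follows from Proposition \ref{prop:filling} and Lemma \ref{lem:flat}, after rescaling $H$. The semipositive form is $\omega_f$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:K3}]
Let $V$ be $\LL_\R$, or the orthogonal complement of the polarization. The period domain is open in the Grassmannian of oriented planes in $V$. Fix $I$ and a base $e_1,e_2,e_3$ of $I$. The polarization is not in $I_\R$, so $V\to I_\R^*$ is surjective. Outside a proper real analytic subset, we can write $\omega(e_3)=s_1\omega(e_1)+s_2\omega(e_2)$ with unique real numbers $s_1,s_2$, and $(s_1,s_2)$ is a real analytic submersion. By Kronecker's theorem, $\omega(I)$ is dense when $1,s_1,s_2$ are linearly independent over $\Q$. The condition \eqref{eq:D} holds for almost every $(s_1,s_2)$. Since there are countably many $I$, the corollary follows from Theorem \ref{thm:K3}.
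\end{proof}

\subsection{Bands in an arbitrary K3 surface}\label{sec:every}

We need examples whose period planes contain prescribed integral vectors. We obtain them from the equilateral triangulations of the sphere studied by Thurston \cite{Thurston}.

\begin{Lemma}\label{lem:examples}
For each $k\ge1$, there is a K3 surface $Z_k$ whose plane $P$ contains a primitive integral vector of square $2k$, and which admits a symplectic local biholomorphism from a flat band. The latter can be chosen injective if $k\ge2$.
\end{Lemma}

\begin{proof}
Glue two sides of an equilateral triangle of side $1$ to obtain a cone with boundary of length $1$. Join two such cones by a cylinder of circumference $1$ made of $2(k-1)$ equilateral triangles. We obtain a sphere $\Sigma\simeq\PP^1$ made of $2k$ triangles. Each vertex has degree $6-m$ with $0\le m\le5$. Let $y$ be a local flat coordinate in which the edges are sixth roots of unity. Then $dy^6=dt^6/g(t)$ for a section $g$ of $\mathcal O_{\PP^1}(12)$, which vanishes to order $m$ at such a vertex and has no other zeros. Let $\pi\colon Z_k\to\Sigma$ be the minimal resolution of $x_2^2=x_1^3+g(t)$. It is an elliptic K3 surface with a section. Put $\zeta:=\ee(1/3)$. Away from the vertices, $Z_k$ is locally a product with $\C_z/\Z[\zeta]$, and a multiple of $dt\wedge dx_1/x_2$ is $\Omega=dy\wedge dz$.

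A strip of triangles parallel to an edge closes up to an immersed flat cylinder with trivial holonomy. Over it we obtain an immersed flat band. If $k\ge2$, we use the embedded cylinder in the construction.

We claim that the periods of $\Omega$ lie in $\Z[\zeta]$. After subtracting a multiple of the section, a 2-cycle can be moved into the inverse image of the 1-skeleton, because $\pi$ is trivial over the open triangles. Modulo the fibres over the vertices, on which $\Omega$ vanishes, it is a sum of products of an edge with a 1-cycle in a fibre. This proves the claim. If $k\ge2$, the tori in the embedded band show that all elements of $\Z[\zeta]$ occur.

Thus $v:=(2/\sqrt3)[\Im\Omega]$ is integral, and it is primitive if $k\ge2$. The areas of $\Sigma$ and of a fibre are $k\sqrt3/2$ and $\sqrt3/2$. Hence $\int\Omega\wedge\overline\Omega=3k$ and $v^2=2k$. For $k=1$, this also shows that $v$ is primitive.
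\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:every}]
Suppose that $P\cap H^2(X,\Z)$ has rank two. Then $X$ has Picard number $20$, and so it has an elliptic fibration. The inverse image of a small annulus around a regular value is a band.

If the intersection is z ero, let $Z$ be a Kummer surface containing a flat band, as in Lemma \ref{lem:kummer}. If it is generated by a vector $v$ of square $2k$, let $Z=Z_k$, and use (K3) to mark $Z$ so that its plane contains $v$. By (K4), (K1) and (K2), either $X$ or its complex conjugate is isomorphic to arbitrarily small deformations of $Z$. We pull back their symplectic forms to a relatively compact part of the flat band, and apply Theorem \ref{thm:persistence}. Since the conclusion is invariant under complex conjugation, the theorem follows.
\end{proof}

\begin{thebibliography}{99}\itemsep=0pt

\bibitem{Arnold} Arnold V.I., Bifurcations of invariant manifolds of differential equations and normal forms of neighborhoods of elliptic curves, \emph{Funct. Anal. Appl.} \textbf{10} (1976), 249--259.

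\bibitem{BakkerLehn} Bakker B., Lehn C., A global Torelli theorem for singular symplectic varieties, \emph{J. Eur. Math. Soc.} \textbf{23} (2021), 949--994.

\bibitem{Brunella} Brunella M., On K\"ahler surfaces with semipositive Ricci curvature, \emph{Riv. Math. Univ. Parma} \textbf{1} (2010), 441--450.

\bibitem{ChenChen} Chen G., Chen X., Gravitational instantons with faster than quadratic curvature decay (III), arXiv:1603.08465.

\bibitem{DPS} Demailly J.-P., Peternell T., Schneider M., Compact K\"ahler manifolds with hermitian semipositive anticanonical bundle, \emph{Compositio Math.} \textbf{101} (1996), 217--224.

\bibitem{Huybrechts} Huybrechts D., \emph{Lectures on K3 surfaces}, Cambridge University Press, 2016.

\bibitem{KU1} Koike T., Uehara T., A gluing construction of K3 surfaces, arXiv:1903.01444.

\bibitem{KU2} Koike T., Uehara T., A gluing construction of projective K3 surfaces, \emph{\'Epijournal G\'eom. Alg\'ebrique} \textbf{6} (2022).

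\bibitem{Krichever} Krichever I.M., Analytic theory of difference equations with rational and elliptic coefficients and the Riemann--Hilbert problem, \emph{Russian Math. Surveys} \textbf{59} (2004), 1117--1154.

\bibitem{Lequen} Lequen F., Presque toute surface K3 contient une infinit\'e d'hypersurfaces Levi-plates lin\'eaires, \emph{J. \'Ec. polytech. Math.} \textbf{10} (2023).

\bibitem{McLean} McLean R.C., Deformations of calibrated submanifolds, \emph{Comm. Anal. Geom.} \textbf{6} (1998), 705--747.

\bibitem{McMullen} McMullen C.T., Dynamics on blowups of the projective plane, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} \textbf{105} (2007), 49--89.

\bibitem{Mochizuki} Mochizuki T., Triply periodic monopoles and difference modules on elliptic curves, \emph{SIGMA} \textbf{16} (2020), 048, arXiv:1903.03264.

\bibitem{Moser} Moser J., On the persistence of pseudo-holomorphic curves on an almost complex torus, \emph{Invent. Math.} \textbf{119} (1995), 401--442.

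\bibitem{Rains} Rains E.M., The noncommutative geometry of elliptic difference equations, arXiv:1607.08876.

\bibitem{Sakai} Sakai H., Rational surfaces associated with affine root systems and geometry of the Painlev\'e equations, \emph{Comm. Math. Phys.} \textbf{220} (2001), 165--229.

\bibitem{SSV} Sibony N., Soldatenkov A., Verbitsky M., Rigid currents on compact hyperk\"ahler manifolds, arXiv:2303.11362.

\bibitem{Thurston} Thurston W.P., Shapes of polyhedra and triangulations of the sphere, \emph{Geom. Topol. Monogr.} \textbf{1} (1998), 511--549.

\bibitem{Ueda} Ueda T., On the neighborhood of a compact complex curve with topologically trivial normal bundle, \emph{J. Math. Kyoto Univ.} \textbf{22} (1983), 583--607.

\bibitem{Verbitsky} Verbitsky M., Ergodic complex structures on hyperk\"ahler manifolds, \emph{Acta Math.} \textbf{215} (2015), 161--182; erratum, arXiv:1708.05802.

\end{thebibliography}

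\end{document}
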